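\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainclly}[maintheorem]{Corollary}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title{Strong unstable directions and finitude of quasi-attractors for vector fields on $n$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
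\maketitle

\begin{abstract}
A {\em quasi-attractor} is a chain recurrence class with arbitrarily small trapping neighborhoods. A {\em strong unstable direction} is a uniformly expanded bundle that dominates a complementary bundle. We show that, for a generic $C^1$ vector field on a closed $n$-manifold, a compact invariant set with a strong unstable direction contains only finitely many quasi-attractors. They are homoclinic classes, and they attract Lebesgue almost every orbit that converges to the set. Nothing is assumed about the complementary bundle, the singularities or the number of homoclinic classes.
\end{abstract}

\section{Introduction}

We prove here that one strong unstable direction is enough for a generic $C^1$ vector field to have finitely many quasi-attractors whose basins have full Lebesgue measure. Wherever such a direction exists, this strengthens both the hypothesis and the conclusion of a theorem of Carballo and Morales \cite{CM}. It also removes the restriction to one-dimensional center from the finiteness theorem for quasi-attractors of Crovisier, Potrie and Sambarino \cite{CPS}.

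We first fix the terminology. Let $M$ be a closed $n$-manifold, $n\geq 3$, and let $\mathcal X^1(M)$ be its space of $C^1$ vector fields. We write $X^t$ for the flow of $X$. A property is {\em generic} if it holds on a residual set. A {\em closed orbit} is a singularity or a periodic orbit. The {\em homoclinic class} of a hyperbolic periodic orbit $p$ is the closure of the transverse intersections of $W^s(p)$ and $W^u(p)$.

A compact invariant set is {\em Lyapunov stable} if it has arbitrarily small positively invariant neighborhoods. An open set $O$ is {\em trapping} if $X^t(\cl O)\subset O$ for $t\geq1$. A {\em quasi-attractor} is a chain recurrence class with arbitrarily small trapping neighborhoods. An {\em attractor} is a transitive set that is the maximal invariant set of a trapping neighborhood. The {\em basin} of either consists of the points whose $\omega$-limit set it contains.

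A compact invariant set $\Lambda$ has a {\em strong unstable direction} if there are a continuous invariant splitting $T_\Lambda M=E\oplus E^{uu}$, with $E^{uu}\neq0$, and $C,a>0$ such that
\[
\|DX^{-t}|E^{uu}_{X^t(x)}\|\cdot\max\{1,\|DX^t|E_x\|\}\leq Ce^{-at}\qquad(x\in\Lambda,\ t\geq0).
\]
Each point of $\Lambda$ then lies on a {\em strong unstable leaf} tangent to $E^{uu}$ \cite{HPS}. The splitting extends to all nearby invariant sets of all nearby vector fields. A nonempty compact invariant set with such a splitting is {\em saturated} if it contains the leaves of its points.

Our motivation is Palis's conjecture \cite{Pa} that, for a dense set of systems, finitely many attractors capture Lebesgue almost every orbit. Carballo and Morales \cite{CM} proved that a generic vector field with finitely many homoclinic classes has finitely many attractors, with a dense union of basins. Bonatti and Crovisier \cite{BC} showed that, generically, the basins of the quasi-attractors always cover a residual set. Neither result measures the basins. Full measure is known for generic three-dimensional flows with finitely many sinks \cite{Mo}; see also \cite{Ok} for skew products with circle fibers.

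For partially hyperbolic diffeomorphisms with {\em one-dimensional} center, Crovisier, Potrie and Sambarino \cite{CPS} proved that the number of quasi-attractors is finite on an open-dense set. In the same setting Crovisier and Potrie \cite{CP}, using work of Avila, Crovisier and Wilkinson \cite{ACW}, showed that the minimal saturated sets are generically the quasi-attractors. In our first result the bundle $E$ is arbitrary.

\begin{maintheorem}\label{A}
A generic $X\in\mathcal X^1(M)$ has the following properties.
\begin{enumerate}
\item A compact invariant set $\Lambda$ with a strong unstable direction contains only finitely many quasi-attractors. Each is a homoclinic class in which the positive orbit of every strong unstable leaf is dense. Moreover, the number of quasi-attractors contained in some fixed neighborhood of $\Lambda$ is bounded over all vector fields close to $X$.
\item For Lebesgue almost every $x\in M$, if $\omega(x)$ has a strong unstable direction, then $\omega(x)$ is a quasi-attractor.
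\end{enumerate}
\end{maintheorem}

This has two global consequences. The first refines the theorem of \cite{CM} under its own hypothesis. The second allows infinitely many homoclinic classes.

\begin{mainclly}\label{B}
Let $X\in\mathcal X^1(M)$ be generic.
\begin{enumerate}
\item If $X$ has finitely many homoclinic classes, then Lebesgue almost every point either lies in the basin of one of the finitely many attractors or converges to a non-attracting homoclinic class with no strong unstable direction.
\item If every chain recurrence class other than a sink has a strong unstable direction, then $X$ has finitely many quasi-attractors, and the union of their basins has full Lebesgue measure.
\end{enumerate}
\end{mainclly}

The examples of Bonatti, Li and Yang \cite{BLY} show that attractors cannot replace quasi-attractors in (2). One would like to discard the last alternative in (1); we do not prove this. Both results come from the following theorem, whose proof uses no connecting lemma.

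\begin{maintheorem}\label{C}
Let $X\in\mathcal X^1(M)$ be generic and let $\Lambda$ be a compact invariant set with a strong unstable direction. There are a neighborhood $U$ of $\Lambda$ and finitely many hyperbolic periodic orbits such that every saturated set in $U$ contains the unstable manifold of one of them. For every $Y$ close to $X$, every nonempty Lyapunov stable set of $Y$ in $U$ contains the continuation of one of these orbits.
\end{maintheorem}

Reversing time gives the corresponding statements for repellers. The proofs also apply to diffeomorphisms, with open sets in place of cross-sections.

\section{Proof of Theorem \ref{A} and Corollary \ref{B}}

In this section we assume Theorem \ref{C}. We use the following properties of a generic vector field.
\begin{itemize}
\item[(G1)] All closed orbits are hyperbolic, and $\cl W^u(p)$ is Lyapunov stable for each periodic orbit $p$ \cite{CMP}.
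\item[(G2)] The chain recurrence class of a periodic orbit is its homoclinic class, and Lyapunov stable chain recurrence classes are quasi-attractors (\cite{BC}; see \cite{CWYZ,GYZ} for the statements for flows).
\item[(G3)] If there are finitely many homoclinic classes, then the nonwandering set is the disjoint union of these classes and finitely many singularities, and each Lyapunov stable $\omega$-limit set is an attractor (\cite{CM}, proof of the main theorem).
\end{itemize}

Fix a countable family $\cQ$ of compact sets that contains arbitrarily small neighborhoods of every compact subset of $M$. For $Q\in\cQ$, let $K_Y(Q)$ be the set of points whose positive $Y$-orbit stays in $Q$. It is compact and varies upper semicontinuously with $Y$. Let $\cU(Q,u)$ be the open set of vector fields whose maximal invariant set in $Q$ is empty or has a strong unstable direction of dimension $u$.

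If a compact positively invariant set contains a local leaf centered at $y$, then it contains the whole leaf of each point of $\omega(y)$. Hence it contains a saturated set. The next lemma combines this remark with a standard density argument (compare \cite{AP}).

\begin{lemma}\label{mass}
If $Y\in\cU(Q,u)$ is $C^2$ and $Q$ contains no saturated set, then $K_Y(Q)$ has zero Lebesgue measure.
\end{lemma}

\begin{proof}
Near the maximal invariant set in $Q$ there is a cone field around $E^{uu}$ that is invariant and expanded under some $g=Y^{t_0}$. Suppose that $K=K_Y(Q)$ has positive measure. After iterating, Fubini's theorem gives a smooth $u$-disc $\Delta$ tangent to the cones whose interior contains a compact set $A\subset K$ of positive measure. We may assume that the positive orbit of $A$ stays well inside the domain of the cones.

Fix a small $r$. Cover $g^m(A)$, with bounded multiplicity, by balls of radius $r$ in $g^m(\Delta)$ centered in $g^m(A)$. Their preimages lie in neighborhoods of $A$ that shrink to $A$ as $m\to\infty$. So in one of the preimages the relative measure of $A$ tends to $1$. The distortion of $g^m$ on these preimages is bounded \cite[Section 2]{ABV}. Thus we obtain balls of radius $r$ in which the relative measure of $K$ tends to $1$. A limit of these balls is a local leaf contained in $K$. This contradicts the hypothesis.
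\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Every saturated set contains a minimal one. Let $Z\subset\Lambda$ be minimal. By the remark above, the positive orbit of any local leaf of $Z$ is dense in $Z$. In particular $Z$ is transitive. By Theorem \ref{C}, $Z$ contains $\cl W^u(p)$ for one of finitely many periodic orbits $p$. This closure is Lyapunov stable by (G1), hence saturated, hence equal to $Z$.

So $Z$ contains the homoclinic class of $p$ and lies in its chain recurrence class. By (G2) the three sets coincide, and $Z$ is a quasi-attractor. Conversely, a quasi-attractor in $\Lambda$ is saturated, so it contains such a $Z$ and equals it. Since distinct quasi-attractors are disjoint, the last sentence of Theorem \ref{C} completes the proof of (1).

The vector fields in $\cU(Q,u)$ with no saturated set in $Q$ form an open set. On it, the measure of $K_Y(Q)$ is upper semicontinuous, and it vanishes on a dense subset by Lemma \ref{mass}. So it vanishes on a residual subset. We take $X$ generic in this sense for all $Q$ and $u$.

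Suppose that $\omega(x)$ has a strong unstable direction and contains no saturated set. Then some neighborhood $Q\in\cQ$ of $\omega(x)$ contains none either, and $X^m(x)\in K_X(Q)$ for a large integer $m$. Such points $x$ form a null set. If instead $\omega(x)$ contains a saturated set, then it contains a quasi-attractor, and equals it by Lyapunov stability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
For (1), by (G3) every $\omega(x)$ is a singularity or lies in a homoclinic class. A hyperbolic singularity is a sink or has a strong unstable direction. Now apply Theorem \ref{A}(2) and (G3).

For (2), suppose that there are infinitely many quasi-attractors. A Hausdorff limit of distinct ones is chain transitive, so it lies in a chain recurrence class. This class is not a sink, which contradicts Theorem \ref{A}(1). The statement on the basins follows from Theorem \ref{A}(2).
\end{proof}

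\section{Proof of Theorem \ref{C}}\label{s3}

The plan is as follows. Inside every saturated set we find a branching invariant subset with a dominated splitting into lines. We then examine the lines in decreasing order of strength. If a line is contracted somewhere, we find a periodic orbit. If not, a perturbation makes it expanded on a smaller branching subset, and a second perturbation shows that the saturated set contains the corresponding unstable discs. For one-dimensional center, these two steps have counterparts in \cite{CP} and \cite{ACW}, where they are expressed through the property SH of \cite{PS} and proved by other methods.

Put $d=n-1$. We call a vector field {\em smooth} if it is $C^\infty$ and all its closed orbits are hyperbolic. Such fields are dense. A {\em section} is a finite union $\Sigma$ of open transverse discs with disjoint closures, which we identify with an open subset of $\R^d$. The return map $f_Y$ is defined at the points whose first return to $\cl\Sigma$ lies in $\Sigma$.

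A {\em block of level $j$} consists of a nonempty open set $\cV\subset\mathcal X^1(M)$, a section $\Sigma$, a compact and possibly empty set $\Omega\subset\Sigma$, and numbers $r,c>0$. We require the following for $Y\in\cV$, with uniform constants.
\begin{itemize}
\item The map $f_Y$ is defined near $\Omega$.
\item Its maximal invariant set $\Lambda_Y$ in $\Omega$ has a dominated splitting into lines $L_1\oplus\dots\oplus L_d$, strongest first, and $L_j$ is uniformly expanded.
\item For $i\leq j$ and $y\in\Lambda_Y$, the local strong unstable manifold $W^i_r(y)$, of intrinsic radius $r$ and tangent to $F_i=L_1\oplus\dots\oplus L_i$, is defined. We call it the {\em $i$-plaque} of $y$.
\end{itemize}
A {\em tree} of $Y$ in the block is a nonempty compact invariant set $\Gamma\subset\Lambda_Y$ in which every $y$ has a {\em sibling}, that is, a point $y'\in\Gamma\cap W^1_r(y)$ with $|y'-y|\geq c$.

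By pulling siblings back we may decrease $r$ at the cost of decreasing $c$. In particular trees are infinite. A uniformly expanded compact invariant set of an injective map is finite, so {\em a block of level $d$ has no trees}.

\begin{prop}\label{start}
Every nonempty open subset of $\cU(Q,u)$ contains the set $\cV$ of a block of level $1$ such that, for $Y\in\cV$, every saturated set in $Q$ contains a tree together with its $1$-plaques.
\end{prop}

\begin{prop}\label{tilt}
Given a block of level $j<d$, there are a block of level $j+1$, with the same section, $\cV'\subset\cV$ and $r'\leq r$, and a finite set $\cP$ of hyperbolic periodic orbits continued over $\cV'$, with the following property. For $Y\in\cV'$ and every tree $\Gamma$ of the first block, either
\begin{enumerate}
\item the closure of the positive orbit of some $j$-plaque of $\Gamma$ contains $W^u(p)$ for some $p\in\cP$, or
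\item $\Gamma$ contains a tree of the second block.
\end{enumerate}
\end{prop}

\begin{prop}\label{kick}
Consider a block of level $j+1\geq2$. For generic $Y\in\cV$, every compact invariant subset of $M$ that contains the $j$-plaques of some tree contains the $(j+1)$-plaques of some tree.
\end{prop}

\begin{proof}[Proof of Theorem \ref{C}]
Start from any nonempty open subset of $\cU(Q,u)$. Propositions \ref{start} and \ref{tilt} give blocks of levels $1,\dots,d$ with $\cV_1\supset\dots\supset\cV_d$, and a finite set $\cP$ of periodic orbits.

Let $Y\in\cV_d$ be generic and let $Z\subset Q$ be saturated. Suppose that $Z$ contains no $W^u(p)$, $p\in\cP$. By Proposition \ref{start}, $Z$ contains a tree of level $1$ with its $1$-plaques. If $Z$ contains a tree of level $j$ with its $j$-plaques, then this tree contains a tree of level $j+1$ by Proposition \ref{tilt}. By Proposition \ref{kick}, $Z$ then contains a tree of level $j+1$ with its $(j+1)$-plaques. At level $d$ we reach a contradiction.

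A Lyapunov stable set contains all the leaves and plaques of its points. For such sets Proposition \ref{kick} is not needed, and the argument applies to every $Y\in\cV_d$.

Countably many of the sets $\cV_d$ have dense union in $\cU(Q,u)$. There are countably many pairs $(Q,u)$, and any $\Lambda$ as in the theorem has a neighborhood $Q$ with $X\in\cU(Q,u)$. The theorem follows.
\end{proof}

\section{Proof of Proposition \ref{start}}

We place many small perturbations so that every leaf meets them, an idea that goes back to \cite{DW,CPS}. We need a version of the topological towers of \cite{BC} that is uniform near closed orbits. A {\em normal disc} is the exponential image of a small ball in $X(x)^\perp$.

\begin{lemma}\label{tower}
There is $k=k(n)$ with the following property. Let $X$ be smooth, let $T\geq1$, and let $\cC$ be the union of the singularities and the periodic orbits of period at most $kT$. There is $\mu>0$ such that, for every small $\delta$, some finite union $\Sigma_0$ of disjoint compact discs satisfies:
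\begin{enumerate}
\item each disc lies in a normal disc of radius at most $\delta$ that is almost orthogonal to $X$;
\item $X^t(\Sigma_0)\cap\Sigma_0=\emptyset$ for $0<t\leq T$;
\item if $\operatorname{dist}(x,\cC)\geq\delta$, then for some $|t|\leq kT$ the point $X^t(x)$ lies in a disc of $\Sigma_0$, at distance at least $\mu\delta$ from its boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants are independent of $\delta$. Choose $k_0=k_0(n)$ so that any $\frac14$-separated subset of $\R^d$ splits into $k_0$ sets that are $10$-separated. Put $T'=k_0n(2T+4)$ and $k=18k_0n$, so that $3T'\leq kT$. Divide $[0,T']$ into intervals $J_1,\dots,J_{k_0}$, each made of $n$ {\em slots} of length $2T+4$.

Let $A$ be the set of points at distance at least $\delta$ from $\cC$. Along orbit segments of bounded length through $A$, the speed is at least a constant times $\delta$. So the holonomies between normal discs, rescaled by $1/\delta$, are defined and uniformly $C^2$ on a ball of definite size.

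For small $c_0$, a normal disc of radius $c_0\delta$ centered in $A$ does not return to itself within time $3T'$. Otherwise, letting $c_0\to0$, the centers would accumulate on $\cC$. Rescaling by their distance to $\cC$ would then give a nonzero periodic vector of the linearized flow or Poincar\'e map, contrary to hyperbolicity.

Using a maximal disjoint family of thinner flow boxes, choose finitely many such {\em initial discs} so that every point of $A$ is within time $1$ of the inner half of one of them. By comparison of volumes, the tube swept out by an initial disc during $[-T',2T']$ meets boundedly many other such tubes. Divide the initial discs into boundedly many classes with disjoint tubes.

We treat the classes in turn. At each stage $\Sigma_0$ is a union of {\em pieces}. A piece is the holonomy image, in a normal disc and after time at most $T'$, of a ball in an initial disc with radius comparable to $\delta$. We maintain three properties:
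\begin{itemize}
\item boundedly many pieces meet each tube;
\item item (2) survives if all radii are increased by $\mu\delta$, where $\mu>0$ depends on the stage;
\item every point in the inner half of a treated disc meets $\Sigma_0$ during $[0,T']$.
\end{itemize}

To treat a new class, first increase the radii by independent random amounts, uniform in $[0,\mu\delta/2]$. Given a disc of the class and $n$ pieces, consider the event that some orbit from the disc passes, during $[0,T']$, within $\mu'\delta$ of all $n$ boundaries. This event forces the vector of the $n$ radii to lie within $C\mu'\delta$ of a Lipschitz image of an $(n-1)$-disc of radius at most $\delta$. So its probability is $O(\mu')$. Each event shares radii with boundedly many others. For small $\mu'$, the Lov\'asz local lemma \cite{AS} gives radii for which none of the events occurs.

Let $A'$ be the set of points, in the inner halves of the discs of the class, that miss $\Sigma_0$ during $[0,T']$. The orbit of such a point passes within $\mu'\delta$ of $\Sigma_0$ at most $n-1$ times, apart from the ends of the segment. So it has a slot free of such passages in each $J_a$. Cover $A'$ by balls of radius $\mu''\delta$ whose centers lie in $A'$ and are $\mu''\delta/4$-separated. Split the balls into $k_0$ families with disjoint doubles. Push each ball of the $a$-th family to the middle of a free slot in $J_a$ of its center, and add it as a piece.

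If $\mu''\ll\mu'$, the three properties persist with a smaller $\mu$. After the last class, one more increase of the radii gives the margin in (3).
\end{proof}

Along a regular orbit, the linear Poincar\'e flow $P^t$ acts on the normal spaces $\mathcal N_t$ and solves an equation $\dot w=G(t)w$ with $\|G\|$ uniformly bounded. We denote singular values by $\sigma_1\geq\dots\geq\sigma_d$. All flags are complete.

\begin{lemma}\label{linear}
Given a smooth $X$ and $\eps>0$, there are $\theta>0$ and $N$ with the following property. For every regular orbit, every $t_1\geq N$ and every flag $\cF$ of $\mathcal N_0$, there is a smooth family $A(t)$ of endomorphisms of $\mathcal N_t$ such that:
\begin{enumerate}
\item $A$ is supported in $[1,N-1]$, $\|A\|\leq\eps$, and $\|\dot A\|$ is uniformly bounded;
\item in each Grassmannian, the time-$t_1$ map $B$ of $\dot w=(G+A)w$ is a $\frac14$-contraction on the ball of radius $\theta$ around the corresponding member of $\cF$.
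\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be spanned by the $i$ most expanded singular directions of the time-$t_1$ map, and let $\Pi(t)$ be the orthogonal projection onto the image of $V$ at time $t$. Add $b(t)\Pi(t)$ to the equation, where $0\leq b\leq\eps/d$ is supported in $[2,N_i]$ and has integral at least $\eps N_i/2d$. The restriction of the time-$t_1$ map to $V$ is multiplied by $\exp\int b$, and the quotient map is unchanged. So the new map has $\sigma_{i+1}/\sigma_i\leq e^{-\eps N_i/2d}$. No singular value has changed by a factor greater than $e^{CN_i}$.

Do this successively for $i=1,\dots,d-1$, with $N_1\gg\dots\gg N_{d-1}\gg1$. All the ratios $\sigma_{i+1}/\sigma_i$ become smaller than any prescribed $\tau$.

Next add a term $b(t)P^tSP^{-t}$ supported in $[1,2]$, with $\int b=1$ and $S$ small and antisymmetric. This precomposes the map with the rotation $e^S$. By compactness there is $\theta>0$, independent of $\tau$, such that a suitable $S$ puts the $i$-dimensional member of $\cF$ at angle at least $2\theta$ from the span of the $d-i$ weakest singular directions, for all $i$. The Lipschitz constants in (2) are then at most $C\tau\theta^{-2}$. Choose $\tau$ accordingly.
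\end{proof}

We also use two known results.

\begin{thm}[\cite{SW}]\label{forest}
There is a uniformly discrete subset of $\R^d$ such that, for every $\beta>0$, every sufficiently long segment passes within $\beta$ of it.
\end{thm}

\begin{thm}[\cite{BG}]\label{bg}
A compact invariant set of $f$ has a dominated splitting with strong bundle of dimension $i$ if $(\sigma_{i+1}/\sigma_i)(Df^m)$ decays exponentially in $m$, uniformly on the set.
\end{thm}

\begin{proof}[Proof of Proposition \ref{start}]
{\em Constants.} Take a smooth $X$ in the given open set. Shrink the set around $X$ so that the bundles $E$ and $E^{uu}$ of its elements lie in fixed thin cones and have uniform constants. The flow direction lies in $E$, so it makes a definite angle with the leaves. Fix a small $\eps$, and let $\theta,N$ be given by Lemma \ref{linear}. Choose $0<\beta\ll\beta'\ll1$, with both ratios small compared with the distortion of the linear flows of that lemma during $[0,N]$.

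Fix a finite $\theta/10$-dense set of flags of $\R^d$, which we call {\em colors}. Take one small translate of the set in Theorem \ref{forest} for each color, and rescale. We obtain a colored $1$-separated set $\mathcal E$ and a large $D$ such that every segment of length $D/2$ passes within $\beta/4$ of a point of each color. Put $\zeta=\min\{\theta/10,\beta/(100D)\}$. Choose $T$ so large that, in time $T-N-2$, small distances in the leaves grow by a factor much greater than $D/\beta$, and the cone around $E^{uu}$ is narrowed to an angle much less than $\zeta$.

Apply Lemma \ref{tower} with $\delta=R\rho$. We will take $R$ large, then $\rho$ small, and finally $Y$ very close to a field $Y_0$ defined below. We write $o(1)$ for errors that these choices make arbitrarily small. We identify the discs of $\Sigma_0$ with subsets of $\R^d$, and their tangent spaces with normal spaces, by maps that are almost isometries.

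\smallskip
{\em The perturbation.} Choose $R_1$, depending only on $X$ and $T$, so that a point at distance at least $R_1\delta$ from $\cC$ stays at distance at least $\delta$ for time $3kT$. A {\em site} is a point $z$ of $\rho\mathcal E$ in a disc of $\Sigma_0$, at distance at least $\mu\delta/2$ from the boundary and at least $R_1\delta$ from $\cC$. For each site choose $t_z\in[kT,3kT]$ such that $X^{t_z}(z)$ lies in $\Sigma_0$ with margin $\mu\delta$. Let $A_z,B_z$ be given by Lemma \ref{linear} for $t_z$ and the color of $z$.

In the coordinates $\exp_{X^t(z)}w$, $w\in\mathcal N_t$, add to $X$ the field
\[
\chi\big(|w|/(\beta'\rho)\big)\,A_z(t)w,
\]
where the bump function $\chi$ equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Its support, the {\em tube} of $z$, lies in $X^{[0,N]}(B(z,\rho/10))$, the ball being taken in $\Sigma_0$. So the tubes are disjoint. The resulting field $Y_0$ satisfies
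\[
\|Y_0-X\|_{C^1}\leq C\eps+o(1),\qquad\|Y_0-X\|_{C^0}<\rho,
\]
and belongs to the given open set. Here the derivative along the flow is $O(\rho/\delta)$, even near singularities.

Call $B(z,\beta\rho)$ the {\em core} of $z$. An orbit from the core stays where $\chi=1$ during $[0,N]$. If it meets no other tube until it reaches $\Sigma_0$ near $X^{t_z}(z)$, then the derivative of this holonomy is $B_z+o(1)$.

\smallskip
{\em Arcs and their children.} Let $Z\subset Q$ be a saturated set of $Y$. Call a pair $(\gamma,\cF)$ {\em admissible} if:
\begin{itemize}
\item $\gamma\subset Z\cap\Sigma_0$ is an arc of length $7D\rho$, obtained by sliding a short arc of a leaf along the flow;
\item $\gamma$ is at distance at least $3\mu\delta/4$ from the boundary of its disc;
\item $\cF$ is a flag whose line is within $\zeta$ of every tangent line of $\gamma$.
\end{itemize}

There is an admissible pair whose distance from $\cC$ is bounded below independently of $\rho$. Indeed, $Z$ has a point at a definite distance from $\cC$, and its orbit reaches $\Sigma_0$ with margin $\mu\delta-O(\rho)$. Orbits meet no tube during the time $T-N-2$ before they reach $\Sigma_0$. So the tangent planes of the projected leaf vary by much less than $\zeta$ on a ball of radius $10D\rho$, and this ball contains the required arc.

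Suppose that $(\gamma,\cF)$ is admissible and at distance at least $2R_1\delta$ from $\cC$. Cut $\gamma$ into seven equal parts, and select two of the second, fourth and sixth; the selection is specified below. Choose a color within $\theta/10$ of $\cF$. Since $\gamma$ is within $\beta\rho/4$ of a segment, each selected part has a subarc of diameter at least $\beta\rho/2$ in the core of a site $z$ of that color.

Follow this subarc along the orbit of $z$. At each later crossing of $\Sigma_0$ near a site, and at the crossing near $X^{t_z}(z)$, its diameter exceeds $10D\rho$ by the choice of $T$. At an intermediate crossing, replace it by a subarc of diameter at least $\rho/10$ that stays at distance at least $3\rho/10$ from all sites. This is possible because the sites of a disc are $\rho$-separated. The arc then meets no other tube. At the last crossing, take a subarc $\gamma'$ of length $7D\rho$. By Lemma \ref{linear}(2), the pair $(\gamma',B_z\cF)$ is admissible. We have obtained two {\em children} of $(\gamma,\cF)$.

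\smallskip
{\em Avoiding $\cC$.} For small $\rho$ we need only consider the closed orbits $p\subset\cC$ that lie in $Q$. For $x$ within $\rho^{2/3}$ of $p$, let $\xi(x)$ be the norm of the $E^{uu}$-component of the displacement of $x$ from the nearest point of $p$. Linearizing along $p$ gives
\[
\xi(Y^{t_0}(x))\geq4\xi(x)-C_0\rho,
\]
with $t_0$ and $C_0$ independent of $p$, $D$ and $T$. Along an admissible arc this component varies at a definite rate and in an almost constant direction. So the points with $\xi<C_0\rho$ lie in a subarc of length $C\rho<D\rho$. We select two parts that miss this subarc.

Then no descendant of the initial pair comes within $2R_1\delta=2R_1R\rho$ of $\cC$. Otherwise, for small $\rho$, the first such descendant would have spent an arbitrarily long preceding time within $\rho^{2/3}$ of some $p$. Early in that time a selection made $\xi\geq C_0\rho$. From then on $\xi$ at least tripled in each interval of length $t_0$, which is a contradiction. So the construction continues indefinitely.

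\smallskip
{\em The tree.} Let $\Sigma$ be the union of the open balls of radius $\rho/5$ around the sites. The successive choices define a Cantor set $K$ in the initial arc. The positive orbit of $K$ meets $\cl\Sigma$ only in cores, so $f_Y$ is the passage from an arc to a child. Put
\[
\Gamma=\bigcap_{m\geq0}\cl\bigcup_{l\geq m}f_Y^l(K)\ \subset Z.
\]
Along these orbits, $Df_Y$ maps the ball of radius $\theta/4$ around each member of the current flag into the next such ball, as a $\frac12$-contraction. The derivative of the action of a matrix on the $i$-th Grassmannian has norm at least $\sigma_{i+1}/\sigma_i$ everywhere. Hence $(\sigma_{i+1}/\sigma_i)(Df_Y^m)\leq2^{-m}$ on $\Gamma$. Also $\sigma_1(Df^m_Y)\geq2^m$, since the arcs are expanded.

These inequalities pass to the compact set of all limit points of the sets $\Gamma$ as $Y\to Y_0$. By Theorem \ref{bg}, this set has a dominated splitting into lines, with $L_1$ expanded. A small compact neighborhood $\Omega$ of it and a small neighborhood $\cV$ of $Y_0$ give a block of level $1$ containing all the sets $\Gamma$.

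Through each $y\in\Gamma$ passes a limit of admissible arcs. It lies in $Z$ and extends a definite length on both sides of $y$. Its backward iterates shrink. Their chords lie well inside the contracted balls of lines above, so they are uniformly transverse to $L_2\oplus\dots\oplus L_d$. Therefore the limit arc lies in the strong unstable curve of $y$. The other child gives a second point of $\Gamma$ on it, at distance between $\rho/2$ and $7D\rho$ from $y$. Pulling back a fixed number of times gives $r$ and $c$, independent of $Y$ and $Z$.
\end{proof}

\section{Proof of Propositions \ref{tilt} and \ref{kick}}

Both proofs use perturbations of a smooth field whose $C^1$ size is fixed while their $C^0$ size tends to zero. Fix a block and a smooth $X\in\cV$, and put $f=f_X$. Extend the bundles $L_i$ continuously to a neighborhood of $\Lambda_X$. Shrink $\cV$ around $X$ so that all plaques are tangent to thin cones around the bundles of $X$. Below, $C$ denotes constants depending only on these data, and $\lambda>1$ is a lower bound for the rates of expansion and domination. We use two facts.

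\begin{itemize}
\item[(R)] If $v$ is smooth, $C^1$-small and supported near $\Omega$, there is a field $Y$ with $f_Y=f\circ(\id+v)$ and $\|Y-X\|_{C^i}\leq C\|v\|_{C^i}$ for $i=0,1$. To get it, suspend the linear isotopy in a short flow box over the support of $v$.
\item[(S)] Let $Y_k\in\cV$ converge to $X$ in the $C^0$ topology, and let $y_k\in\Lambda_{Y_k}$ converge to $y$. For $r'\leq r$, every limit of the discs $W^i_{r'}(y_k)$ lies between $W^i_{r'/2}(y)$ and $W^i_{r'}(y)$. Indeed, such a limit is a Lipschitz graph whose backward iterates shrink and have their chords in the cones. In particular, limits of trees are trees.
\end{itemize}

Let $g=f_Y$ with $Y\in\cV$, let $(y_t)$ be an orbit in $\Lambda_Y$, and put $A_t=Df(y_t)$. This sequence of matrices has a dominated splitting into lines close to the $L_i$. Fix $i$ not greater than the level of the block, and let $a_t$ be the expansion of the $i$-th line from time $0$ to time $t$. Then $a_{t+m}\geq\lambda^ma_t/C$ and $a_{t+1}\leq Ca_t$.

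Write $w=w^++w^0+w^-$ for the components of a vector along the stronger lines, the $i$-th line and the weaker lines. Suppose that $w_{t+1}=A_tw_t+e_t$ for $0\leq t<T$, and put $e=\sum|e_t|/a_t$. Variation of constants gives
\begin{equation}\label{green}
\begin{gathered}
\frac{|w_t^+|}{a_t}\leq C\Big(\frac{|w_T^+|}{a_T}+e\Big),\qquad
\frac{|w_t^-|}{a_t}\leq C(|w_0^-|+e),\\
\Big|\frac{|w_t^0|}{a_t}-\frac{|w_{t'}^0|}{a_{t'}}\Big|\leq Ce
\qquad(0\leq t,t'\leq T).
\end{gathered}
\end{equation}

\begin{lemma}\label{dist}
For small $r_1>0$ the following holds. Let $q_T\in W^i_{r_1}(y_T)$, with backward orbit $(q_t)$. Let $s_t$ bound $|g-f|$ at $y_t$ and $q_t$, and put $\bar s=\sum_{0\leq t<T}s_t/a_t$. Then
\[
|q_0-y_0|\leq C\big(|q_T-y_T|/a_T+\bar s\big).
\]
If $i=1$, then also $|q_0-y_0|\geq|q_T-y_T|/(Ca_T)-C\bar s$.
\end{lemma}

\begin{proof}
Put $w_t=q_t-y_t$ and $R=\max|w_t|/a_t$. Since $f$ is $C^2$, we have $|e_t|\leq C|w_t|^2+2s_t$. Since $\sum|w_t|\leq Cr_1$, it follows that $e\leq C(r_1R+\bar s)$. The cone condition gives $|w_t^-|\leq|w_t^++w_t^0|$. So \eqref{green} yields $R\leq C(|w_T|/a_T+r_1R+\bar s)$, and for small $r_1$ the middle term is absorbed. If $i=1$, then $|w_t|$ is comparable to $|w_t^0|$, and the last inequality of \eqref{green} gives the lower bound.
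\end{proof}

The next lemma says that trees branch at every scale above the $C^0$ size of the perturbation.

\begin{lemma}\label{many}
There is $b>0$ with the following property. Let $\Gamma$ be a tree of $Y\in\cV$, let $y\in\Gamma$ and $l\geq1$, and suppose that $t\leq b$ and $b^lt\geq\|f_Y-f\|_{C^0}$. Then $\Gamma\cap W^1_r(y)$ contains $2^l$ points within $t$ of $y$ whose mutual distances are at least $b^lt$.
\end{lemma}

\begin{proof}
Put $s=\|f_Y-f\|_{C^0}$. Each point of $\Gamma$ has another point of $\Gamma$ in its plaque $W^1_{r_1}$, at a definite distance. Take such a point for $g^T(y)$ and pull it back $T$ times. By Lemma \ref{dist}, its distance from $y$ is comparable to $1/a_T$, up to an error $Cs$. So there is $0<c'<1$ such that, whenever $s/c'\leq t'\leq c'$, some point of $\Gamma\cap W^1_r(y)$ lies at distance between $c't'$ and $t'$ from $y$.

Apply this successively at the scales $t'=\frac t2(c'/8)^m$, $0\leq m<l$, each time to all the points already obtained. Two points that part at scale $t'$ remain at distance at least $c't'/2$.
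\end{proof}

\begin{proof}[Proof of Proposition \ref{tilt}]
{\em Walls.} Choose finitely many smooth functions $\chi_\alpha\geq0$ with small supports and with sum $1$ near $\Lambda_X$. For each $\alpha$ choose a basis $(e_{\alpha i})$ of $\R^d$ whose dual forms $\ell_{\alpha i}$ do not vanish on $L_1$ near the support of $\chi_\alpha$. After shrinking $\cV$, we have $|\ell_{\alpha i}(w)|\geq|w|/C$ for all short chords $w$ of $1$-plaques there. Given $\kappa,\rho>0$, call a point $x$ {\em clear} if
\[
\operatorname{dist}(\ell_{\alpha i}(x),\rho\Z)\geq\kappa\rho\quad\text{for all $i$ and all $\alpha$ with }\chi_\alpha(x)\neq0.
\]
The following avoidance argument is in the spirit of Schmidt's game \cite{Sc}.

\begin{claim}
There are $\kappa,\kappa'>0$ such that, if $\rho$ is small and $\|f_Y-f\|_{C^0}\leq\kappa'\rho$, every tree $\Gamma$ of $Y\in\cV$ contains a nonempty compact invariant set $\Gamma'$ of clear points. Each $y\in\Gamma'$ has a point of $\Gamma'\cap W^1_r(y)$ at distance at least $\kappa'\rho$.
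\end{claim}

Let $m_1$ be the number of forms. Choose integers $k,l$ with $km_1+2\leq2^l\leq2km_1+4$ and $\lambda^{-k}\ll b^l$. This is possible because $b^{-l}$ grows only polynomially in $k$. Choose $\tau>0$ so that, during $k$ iterates, each form varies by less than $\rho/4$ on the images of a ball of radius $\tau\rho$.

Given $y\in\Gamma$, Lemma \ref{many} provides $2^l$ candidates within $\tau\rho$ of $y$, if $\kappa'\leq b^l\tau$. At a time $0\leq m<k$, consider a form whose support is near the orbit. Its values at the images of the candidates differ pairwise by at least $\mu_m=\lambda^mb^l\tau\rho/C$, and lie in an interval of length $\rho/4$. So at most one of them is at distance less than $\mu_m/2$ from $\rho\Z$. Discard the corresponding candidate. At least two candidates survive all $m$ and all forms.

Keep two survivors, apply $g^k$ to each, and repeat. All the later choices together move the point at time $m$ by at most $C\lambda^{m-k}\tau\rho$, which is much less than $\mu_m$. So the infinite sequences of choices define a Cantor set in $\Gamma\cap W^1_r(y)$ whose forward orbits are clear, with $\kappa=\mu_0/(4\rho)$. At every time, the other choice at the current stage gives a second orbit on the same $1$-plaque, at distance between $\mu_0/C$ and $C\rho$. The set $\Gamma'$ of limit points of the forward images of the Cantor set proves the claim.

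\smallskip
{\em Periodic orbits.} Fix $\eps>0$ very small compared with $\kappa$, $\kappa'$ and the size of $\cV$, and put $\delta=\frac14\log(1+\eps)$. On $\Lambda_X$ use a metric in which the lines $L_i$ are orthogonal and domination and expansion hold in one step. Let $\psi=\log\|Df|L_{j+1}\|$, with Birkhoff sums $\psi_m$, and consider the compact set
\[
H=\{y\in\Lambda_X:\psi_m(y)\leq-\delta m\text{ for all }m\geq0\}.
\]
Each $y\in H$ has infinitely many forward iterates $z$ with $\psi_m(z)\leq-\delta m/2$ for all $m\geq0$. Two of them are as close as we wish.

We apply the Liao--Gan shadowing lemma \cite{Ga}. In our setting it says that an orbit segment satisfying these inequalities, with sufficiently close endpoints, is shadowed arbitrarily well by a periodic orbit. This orbit inherits the inequalities with $\delta/3$. So it is hyperbolic, it has unstable dimension $j$ for $f$, and its local stable manifold near $z$ has a size depending only on $\delta$. This stable manifold crosses the $j$-plaque of $z$ transversely.

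By compactness there is a finite set $\cP$ of such orbits with the following property: every $y\in H$ has an iterate $z$ such that the interior of $W^j_{r/2}(z)$ meets $W^s(\cP)$ transversely. Let $S$ be the set of points of $\Lambda_X$ with no such iterate, forward or backward. It is compact, invariant, and disjoint from $H$ and $\cP$.

An ergodic measure with $\int\psi<-\delta$ gives positive measure to $H$, so $S$ carries none. Hence there are $m_0$ and a compact neighborhood $O$ of $S$, disjoint from $\cP$, such that
\begin{equation}\label{lower}
\psi_{m_0}\geq-2\delta m_0\quad\text{on }O\cap\Lambda_X.
\end{equation}
If $S$ is empty, take $O$ empty.

\smallskip
{\em The perturbation.} Let $\chi$ be a smooth cutoff equal to $1$ near $O$ and to $0$ near $\cP$. Let $\phi$ be a smooth function of period $1$ with $|\phi|\leq1$ and $|\phi'|\leq C/\kappa$, such that $\phi'=1$ at distance at least $\kappa/2$ from $\Z$. Put
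\[
v(x)=\eps\rho\,\chi(x)\sum_{\alpha,i}\chi_\alpha(x)\,\phi\big(\ell_{\alpha i}(x)/\rho\big)\,e_{\alpha i}.
\]
Then $\|v\|_{C^1}\leq C\eps/\kappa+O(\rho)$ and $\|v\|_{C^0}\leq C\eps\rho$. At clear points of $O$ near $\Lambda_X$ we have $Dv=\eps\id+O(\rho)$. Let $Y_0\in\cV$ be given by (R). Take $\rho$ small, and then a small neighborhood $\cV'$ of $Y_0$. Let $\Omega'$ be the set of clear points of $\Omega\cap O$.

For $Y\in\cV'$, along orbits in $\Omega'$ we have $Df_Y=(1+\eps)Df+o(1)$. By \eqref{lower}, the line $L_{j+1}$ is expanded there with exponent at least $\log(1+\eps)-3\delta>0$. So $\cV'$ and $\Omega'$ define a block of level $j+1$. By the claim, with suitable $r'$ and $c'$, every tree contained in $O$ satisfies (2).

It remains to see that, for small $\rho$, the other trees satisfy (1). If not, let $\rho\to0$ and choose a point outside $O$ in each offending tree. These points accumulate on $\Lambda_X\setminus S$. By (S), a fixed iterate of some $j$-plaque of the tree contains a disc that is $C^0$-close to a disc crossing $W^s_{loc}(p)$ transversely, for some $p\in\cP$. We may take the crossing in the neighborhood of $p$ where $Y_0=X$.

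Take any small disc transverse to $W^u(p)$. By the $\lambda$-lemma, its backward iterates contain discs converging to $W^s_{loc}(p)$. These meet the iterated plaque, because a transverse crossing survives $C^0$ perturbations. So the positive orbit of the plaque accumulates on every point of $W^u(p)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kick}]
{\em Reduction.} Fix $Q\in\cQ$ and write $K_Y=K_Y(Q)$. Let $\mathcal A_i$ be the set of $Y\in\cV$ having a tree whose $i$-plaques lie in $K_Y$. It is closed in $\cV$. We show that $\mathcal A_j\setminus\mathcal A_{j+1}$ has empty interior, and so is nowhere dense. This suffices. Indeed, for generic $Y$ and a set $Z$ as in the statement, every neighborhood $Q\in\cQ$ of $Z$ then contains the $(j+1)$-plaques of a tree, and we pass to a limit.

Suppose that $\mathcal A_j\setminus\mathcal A_{j+1}$ contains an open set. We may assume that this set is $\cV$, with $X$ and $f$ as above. Let $\cT_Y$ be the union of the trees of $Y$ whose $j$-plaques lie in $K_Y$. It is itself a tree. By (S) and the expansion of plaques, it is upper semicontinuous at $X$ in the $C^0$ topology.

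No $y\in\cT_X$ has $W^{j+1}_{r_1/2}(y)\subset K_X$. Otherwise, consider the points of $\cT_X$ along whose whole orbit the $(j+1)$-plaques lie in $K_X$. They form a compact invariant set that contains $\omega(y)$ and the siblings in $\cT_X$ of its points. This would give $X\in\mathcal A_{j+1}$.

By (S) and compactness, there is therefore $\eta>0$ such that the following holds for any two fields $Y,Y'\in\cV$ that are $C^0$-close to $X$:
\begin{equation}\label{hole}
\text{for }y\in\cT_{Y'}\text{ there is }q\in W^{j+1}_{r_1}(y)\text{ with }B(q,\eta)\cap K_Y=\emptyset.
\end{equation}
The plaque here is that of $Y'$. We will push the $j$-plaques into these holes.

\smallskip
{\em Constants.} Choose $\eta'\ll\min\{\eta,r_1\}$ and a small $\eps$. Cover the product of a ball of radius $3$ in $\R^j$ and a ball of radius $5$ in $\R^{d-j}$ by $m_0$ products of sets with diameters $1/2$ and $\eta'\eps/2$. Take $l$ with $2^l>m_0$, and put $D=7b^{-l}$. Then take $N$ with $\lambda^{-N}\ll\eta'\eps/D$.

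There are open sets $O_0\Subset O\subset\Sigma$ such that $\cl O$ is disjoint from its first $N$ iterates and every tree of $X$ meets $O_0$. To see this, apply Lemma \ref{tower} with a large $T$. Trees are infinite and form a compact family, so for small $\delta$ each has a point at distance at least $\delta$ from $\cC$. Now slide into $\Sigma$, by a bounded time, those discs of $\Sigma_0$ that meet the flow orbits of $\Lambda_X$.

Finally take $\rho$ small and put $s=\eps\rho$. A {\em kick} at $z$ is a diffeomorphism supported in $B(z,\rho)$, equal to a translation on $B(z,\rho/2)$, moving points by at most $s$, and within $C\eps$ of the identity in the $C^1$ topology. A field $Y$ given by (R) is {\em kicked} if $f_Y=f\circ h$, where $h$ is a product of kicks with disjoint supports in $O$. Kicked fields belong to $\cV$ and are $C^0$-close to $X$. In particular,
\begin{equation}\label{meets}
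\cT_Y\cap O_0\neq\emptyset\quad\text{for every kicked }Y.
\end{equation}

Points of $O$ have met no kick during their last $N$ iterates. So, within distance $10D\rho$ of a point $y\in O_0$, the $j$-plaques of kicked fields have slope at most $C\lambda^{-N}+o(1)$ with respect to $F_j(y)$. Over this distance they deviate from planes parallel to $F_j(y)$ by much less than $\eta's$. Define the slab
\[
P(y)=\{y+w+w':\ w\in F_j(y),\ |w|\leq D\rho,\ |w'|\leq\eta's\}.
\]

\begin{claim}
Let $Y'$ be kicked and $y\in\cT_{Y'}\cap O_0$. Let $z\in\cT_{Y'}\cap W^1_r(y)$ be within $D\rho$ of $y$ and farther than $3\rho$ from the centers of the kicks of $Y'$. Then there is a kick at $z$ such that $\cT_Y\cap P(y)=\emptyset$ for every kicked $Y$ that includes this kick.
\end{claim}

Let $(z_t)$ be the orbit of $z$ under $f_{Y'}$, and define $A_t$ and $a_t$ along it with $i=j+1$. Let $T$ be the first time at which $a_T\geq C_1r_1/s$, where $C_1$ is a large constant. Take $q_T\in W^{j+1}_{r_1}(z_T)$ as in \eqref{hole}, with backward orbit $(q_t)$. The choice in \eqref{hole} can be made independently of $Y$.

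Lemma \ref{dist} first gives $|q_0-z|\leq Cs<\rho$. So neither $q_t$ nor $z_t$ meets a kick for $0\leq t\leq N$. A second application of the lemma gives
\[
|q_0-z|\leq C(s/C_1+\lambda^{-N}s)\leq s.
\]
We choose the kick at $z$ that translates $z$ to $q_0$.

Let $Y$ include this kick, put $g=f_Y$, and suppose that $\cT_Y$ has a point in $P(y)$. The $j$-plaque of this point lies in $K_Y$ and passes within $C\eta's$ of $z$. So its image under the kick contains a graph
\[
\{q_0+w^++\varphi(w^+):|w^+|\leq s\},\qquad|\varphi|\leq C\eta's,
\]
where $\varphi$ takes values in the sum of the remaining lines. We look for a point of this graph that follows $(q_t)$.

Put $e_t(w)=g(q_t+w)-q_{t+1}-A_tw$, with $f$ in place of $g$ when $t=0$. Let $R=C_2\eta's$ with $C_2$ a large constant, and consider the sequences $(w_t)_{0\leq t\leq T}$ with $|w_t|\leq Ra_t$. Since $a_T\leq Cr_1/s$ and $\eta'$ is small, they satisfy $\sum|w_t|\leq r_1$ and $|w_T|<\eta$. Moreover
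\[
|e_t(w_t)|\leq C\big(|w_t|+|q_t-z_t|\big)|w_t|+Cs\,\mathbf 1_{\{t>N\}},
\]
so $\sum|e_t(w_t)|/a_t\leq C(r_1R+\lambda^{-N}s)$.

To such a sequence associate the solution of
\[
\tilde w_{t+1}=A_t\tilde w_t+e_t(w_t),\qquad\tilde w_T^+=0,\qquad\tilde w_0^0+\tilde w_0^-=\varphi(w_0^+).
\]
By \eqref{green}, $|\tilde w_t|/a_t\leq C(\eta's+r_1R+\lambda^{-N}s)\leq R$. Brouwer's theorem gives a fixed sequence. It describes a point of the plaque whose $T$-th iterate lies in $B(q_T,\eta)$. Since $K_Y$ is positively invariant, this contradicts \eqref{hole} and proves the claim.

\smallskip
{\em Adding kicks.} Start with $X$. Given the current kicked field $Y'$, choose $y\in\cT_{Y'}\cap O_0$ by \eqref{meets}, and add a kick at a point $z$ as in the claim. By the claim, each chosen point $y$ lies outside the slabs of all earlier ones.

We check that $z$ always exists. Lemma \ref{many} gives $2^l>m_0$ candidates within $D\rho$ of $y$, at mutual distances at least $7\rho$. Each earlier kick excludes at most one of them. If it does exclude one, the point chosen for that kick lies within $3D\rho$ of $y$ and within $5\rho$ of the plane $y+F_j(y)$. This region is covered by $m_0$ boxes with diameters $D\rho/2$ along $F_j(y)$ and $\eta's/2$ across it. For small $\rho$, any point of such a box has the whole box in its slab. So each box contains at most one earlier chosen point, and some candidate remains.

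Thus the process never stops. But the chosen points are $\eta's$-separated and lie in a bounded set. This contradiction proves the proposition.
\end{proof}

We end by locating the obstacle to discarding the last alternative in Corollary \ref{B}(1). Propositions \ref{tilt} and \ref{kick} concern trees only. The strong unstable direction is needed to pass from a set of positive measure to a tree, through Lemma \ref{mass} and Proposition \ref{start}. If the strongest bundle of a class merely expands volume, we do not know how to obtain curves whose size is uniform over an open set of vector fields.

\end{document}
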